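\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\Ten}{\mathrm{Ten}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Orb}{\mathsf{Orb}}
\newcommand{\Age}{\mathsf{Age}}

\title{\large\bf INFINITE P-ADIC RANDOM TENSORS: ERGODIC MEASURES, ORBIT CLOSURES AND EQUIDISTRIBUTION}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

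\begin{abstract}
Bufetov and Qiu \cite{BQ} classified the ergodic measures on infinite $p$-adic matrices, and Assiotis \cite{Assiotis} decomposed the $p$-adic Hua measures in terms of them. We solve the classification problem for tensors of every order over every non-Archimedean local field. The ergodic measures for $\GL(\infty,\cO)$ are the linear images of Haar measure on a single compact nilpotent group, built from iterated sums. Moreover, every bounded orbit equidistributes in its closure, and ergodic measures are in bijection with compact orbit closures. We obtain corresponding results for mixed tensors, in particular for matrices under conjugation, for the symplectic group and, in odd residue characteristic, for the split orthogonal group. The proofs use Ramsey's theorem in place of orbital integrals.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Setting and history of the problem}

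A probability measure invariant under an inductive limit of compact groups is a mixture of ergodic ones, so the first task in studying such an action is to list the ergodic measures. For real and complex matrices this was done by Aldous \cite{Aldous}, Pickrell \cite{Pickrell}, and Olshanski and Vershik \cite{OV}. Kallenberg \cite{Kallenberg} settled the case of real arrays with any number of indices: those invariant under rotations are built from multiple Wiener--It\^o integrals.

Over a non-Archimedean local field with ring of integers $\cO$, the rotation group is replaced by $\GL(\infty,\cO)$. Bufetov and Qiu \cite{BQ} found the ergodic measures for the two-sided action on infinite matrices and, in odd residue characteristic, for symmetric matrices. Qiu \cite{Qiu} treated skew-symmetric matrices, and Evans and Raban \cite{ER} treated vectors. Our starting point is the paper of Assiotis \cite{Assiotis}, which shows that Neretin's $p$-adic Hua measures \cite{Neretin} are Hall--Littlewood mixtures of the measures of Bufetov and Qiu. Van Peski \cite{VP} later derived this decomposition and the two-sided classification from the boundary of a branching graph.

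These non-Archimedean results rest on a normal form for the finite-dimensional orbits, such as the list of singular numbers of a matrix. No such normal form is available for tensors with three or more indices, or for matrices up to conjugation by $\GL(n,\cO)$. As far as we know, the ergodic measures were not known in these cases.

We classify the ergodic measures on tensors of every order, with no restriction on the field. We also show that the action is rigid in the manner of Ratner's theorems on unipotent flows: the closure of \emph{every} bounded orbit is the support of exactly one ergodic measure, and the orbit equidistributes with respect to it. When the residue characteristic exceeds the order of the tensors, the ergodic measures are laws of series in independent Haar tensors, which is the non-Archimedean counterpart of Kallenberg's theorem. In small residue characteristic such series do not suffice, and the general answer involves a non-commutative group.

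We follow Vershik's method of approximation from finite dimensions \cite{Vershik}, but in place of a normal form we use the \emph{age} of a tensor, the set of all finite tensors obtained from it by linear maps. There are three steps. First, the limit of the orbital measures exists and depends only on the age. Second, modulo any power of the uniformizer, every age is the age of a tensor whose entries depend only on the relative order of their indices and on finitely many labels. Sampling such a tensor amounts to running a random walk on a nilpotent group. Third, two such descriptions of one age differ by an invertible change of variables, which allows us to pass to the $p$-adic limit.

The second step owes much to work on polynomial functors. The induction scheme is Draisma's \cite{Draisma}. Bik, Draisma, Eggermont and Snowden \cite{BDES} used it to parametrize $\GL$-varieties in characteristic zero, and Blatter, Draisma and Rupniewski \cite{BDR} used it to show that tensors over a finite field are well-quasi-ordered by restriction. Our Lemma \ref{Embedding} is a version, for finite abelian $p$-groups, of the embedding theorem of \cite{BDR}. What we add is the combination with Ramsey's theorem, which yields an exact parametrization for every $p$.

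\subsection{Preliminaries}

Let $F$ be a non-Archimedean local field with ring of integers $\cO$, uniformizer $\varpi$ and residue characteristic $p$. The reader may keep in mind $F=\mathbb{Q}_p$, $\cO=\Z_p$, $\varpi=p$. Write $[n]=\{1,\dots,n\}$ and $[\infty]=\N$. For a ring $A$, let $\Ten_e(n,A)=A^{[n]^e}$ be the space of tensors of order $e$. We fix orders $d_1,\dots,d_\nu\ge1$ and put
\[
\Ten(n,A)=\Ten_{d_1}(n,A)\times\dots\times\Ten_{d_\nu}(n,A),\qquad d=\max(2,d_1,\dots,d_\nu).
\]
Elements of this space are also called tensors. We give $\Ten(\infty,F)$ the product topology and write $T_n\in\Ten(n,F)$ for the $n$-corner of $T$. We let $\|T\|$ be the supremum of the absolute values of the entries, and call $T$ \emph{bounded} if $\|T\|<\infty$.

A matrix $g$ over $\cO$, not necessarily square, with finitely many non-zero entries in each row acts on tensors by
\[
(g\cdot T)_{i_1\dots i_e}=\sum_{j_1,\dots,j_e}g_{i_1j_1}\cdots g_{i_ej_e}T_{j_1\dots j_e}.
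\]
In particular, the group $\GL(\infty,\cO)=\bigcup_n\GL(n,\cO)$ acts on $\Ten(\infty,F)$. An invariant Borel probability measure is \emph{ergodic} if all invariant Borel sets have measure $0$ or $1$. The \emph{orbital measure} $\Orb_n(T)$ is the law of $g\cdot T$ for Haar distributed $g\in\GL(n,\cO)$. Weak convergence of probability measures is denoted by $\Longrightarrow$.

\subsection{The classification for matrices}

Let $\Delta$ be the set of non-increasing sequences $\mathbf{k}=(k_j)_{j\ge1}$ in $\Z\cup\{-\infty\}$. Write $k_\infty=\lim k_j$ and $\varpi^{\infty}=0$. Let $X_i^a,Y_j^a,Z_{ij}$ be independent and Haar distributed on $\cO$, and set
\[
\mathbf{A}_{\mathbf{k}}=\Big[\sum_{a:\,k_a>k_\infty}\varpi^{-k_a}X_i^aY_j^a+\varpi^{-k_\infty}Z_{ij}\Big]_{i,j\in\N}.
\]

\begin{thm}[Bufetov and Qiu \cite{BQ}]\label{BQTheorem}
The map $\mathbf{k}\mapsto\mathsf{Law}(\mathbf{A}_{\mathbf{k}})$ is a bijection from $\Delta$ onto the set of ergodic measures for the action of $\GL(\infty,\cO)\times\GL(\infty,\cO)$ on infinite matrices by left and right multiplication.
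\end{thm}

We use this theorem only in Corollary \ref{Conjugation}.

\subsection{The signature group}

A \emph{word} $w$ of order $|w|=e$ consists of \emph{letters} $a_1,\dots,a_e\in\N$ and a surjection $\tau:[e]\to[r]$, for some $r$. We only consider words with $1\le|w|\le d$. Given a finite sequence $\xi=(\xi(1),\dots,\xi(L))$ of $n\times\infty$ matrices over $\cO$, where $n\le\infty$, define a tensor of order $e$ by
\[
\sS_w(\xi)_{i_1\dots i_e}=\sum_{1\le t_1<\dots<t_r\le L}\ \prod_{s=1}^e\xi(t_{\tau(s)})_{i_s,a_s}.
\]
For example, if $\xi^a(t)$ denotes the $a$-th column of $\xi(t)$, the words of order two give the sums of $\xi^a(t)\otimes\xi^{a'}(t')$ over $t=t'$, over $t<t'$ and over $t>t'$. The family $(\sS_w(\xi))_w$ is the iterated-sums signature of Diehl, Ebrahimi-Fard and Tapia \cite{DET}, arranged into tensors.

Let $\mathfrak{m}(n)=\prod_w\Ten_{|w|}(n,\cO)$. For $0<j<r$, the positions $s$ with $\tau(s)\le j$ and those with $\tau(s)>j$ cut $w$ into two words $w',w''$, and cut a multi-index $\mathbf{i}$ into $\mathbf{i}',\mathbf{i}''$. The product
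\[
(xy)_w(\mathbf{i})=\sum_{0<j<r}x_{w'}(\mathbf{i}')\,y_{w''}(\mathbf{i}'')
\]
makes $\mathfrak{m}(n)$ a compact associative $\cO$-algebra with $\mathfrak{m}(n)^{d+1}=0$. Hence $1+\mathfrak{m}(n)$ is a compact nilpotent group. We write $x_w$ for the coordinates of $x-1$ when $x\in1+\mathfrak{m}(n)$, so that the group law reads
\begin{equation}\label{Triangular}
(xy)_w=x_w+y_w+(\text{products of coordinates of order less than }|w|).
\end{equation}
Let $\sS(\xi)\in1+\mathfrak{m}(n)$ be the element with coordinates $\sS_w(\xi)$. Splitting the range of summation shows that $\sS(\xi)\sS(\xi')$ is the signature of the concatenation of $\xi$ and $\xi'$.

\begin{defn}
The \emph{signature group} $\cS(n)$ is the closure of the set of all $\sS(\xi)$ in $1+\mathfrak{m}(n)$. It is a closed subsemigroup of a compact group, and hence a group. We write $\cS=\cS(\infty)$.
\end{defn}

Matrices act on each coordinate $x_w$. This action is by group homomorphisms, and $g\cdot\sS(\xi)=\sS(g\xi)$. Thus $\GL(\infty,\cO)$ acts on $\cS$ by automorphisms and preserves its Haar probability measure.

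\begin{defn}
Let $\mathcal{C}$ be the Banach space, with the supremum norm, of families $c=(c^s_w:s\in[\nu],\ |w|=d_s)$ of elements of $F$ that tend to zero. For $c\in\mathcal{C}$ define
\[
f_c:\cS\to\Ten(\infty,F),\qquad f_c(x)=\Big(\sum_{|w|=d_s}c^s_w\,x_w\Big)_{s\in[\nu]},
\]
and let $\mu_c$ be the image under $f_c$ of the Haar measure of $\cS$.
\end{defn}

A \emph{substitution} is a map $\theta:\cS\to\cS$ of the form $(\theta x)_w=\sum_{|v|=|w|}\theta_{wv}x_v$, with finite sums and $\theta_{wv}\in\cO$. It need not be a group homomorphism. Let $\Aut(\cS)$ be the group of substitutions that have an inverse of the same form. It acts isometrically on $\mathcal{C}$ by $f_{c\theta}=f_c\circ\theta$.

\subsection{Main results}

\begin{thm}\label{Main}
Consider the action of $\GL(\infty,\cO)$ on $\Ten(\infty,F)$.
\begin{enumerate}
\item The ergodic measures are exactly the measures $\mu_c$, $c\in\mathcal{C}$.
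\item For every bounded tensor $T$ there is $c\in\mathcal{C}$ such that
\[
\overline{\GL(\infty,\cO)\cdot T}=f_c(\cS)=\operatorname{supp}\mu_c\qquad\text{and}\qquad\Orb_n(T)\Longrightarrow\mu_c.
\]
If $T$ is unbounded, no subsequence of $\Orb_n(T)$ converges weakly.
\item The following are equivalent: $\mu_c=\mu_{c'}$; $f_c(\cS)=f_{c'}(\cS)$; $c'$ lies in the norm closure of $c\,\Aut(\cS)$.
\item The set of ergodic measures is weakly closed. Moreover, $\mu_{c_j}\Longrightarrow\mu_c$ if and only if, for every $N$, the set of $N$-corners of $\operatorname{supp}\mu_{c_j}$ converges to that of $\operatorname{supp}\mu_c$ in the Hausdorff metric.
\end{enumerate}
In particular, taking supports is a bijection from ergodic measures onto compact orbit closures.
\end{thm}

The theorem applies to closed invariant subsets as well, such as the symmetric or the alternating tensors.

We next describe four further actions. Fix $\ell\ge1$ and give each index $i\in\N$ a \emph{colour} in $[\ell]$, its residue modulo $\ell$. If each slot of each of our $\nu$ tensors is also assigned a colour, let $\rho$ be the projection of $\Ten(\infty,F)$ that keeps the entries in which every index has the colour of its slot and sets the others to zero. Let $J$ be the infinite matrix with $J_{2i-1,2i}=1$ for all $i$ and all other entries zero. In each case below, $G=\bigcup_nG_n$ acts on $\rho\Ten(\infty,F)$, where $G_n\subset\GL(\ell n,\cO)$.
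\begin{itemize}
\item \emph{Separate.} All $d_s$ equal $d$, $\ell=d$, slot $s$ has colour $s$, and $G_n=\GL(n,\cO)^d$ consists of the colour-preserving matrices. For one tensor of order two, this is the action in Theorem \ref{BQTheorem}.
\item \emph{Mixed.} Here $\ell=2$, the slots are coloured arbitrarily, and $h\in G_n=\GL(n,\cO)$ acts by $h$ on colour $1$ and by $(h^t)^{-1}$ on colour $2$. Put $\varepsilon=0$.
\item \emph{Symplectic} ($\varepsilon=-1$) and \emph{orthogonal} ($\varepsilon=1$, $p$ odd). Here $\ell=2$, $\rho$ is the identity, and $G_n$ is the stabilizer of $J+\varepsilon J^t$ in $\GL(2n,\cO)$.
\end{itemize}
In the last three cases $G$ fixes $B=J+\varepsilon J^t$. Let $w_0$ be the word with $\sS_{w_0}(\xi)=\sum_t\xi^1(t)\otimes\xi^2(t)$, and put $b(x)=x_{w_0}+\varepsilon x_{w_0}^t$. In the separate case put $B=0$ and $b=0$. Then $b$ is a homomorphism from $\cS$ to the additive group of matrices, and $\cS^B=b^{-1}(B)$ is a coset of its kernel. We equip $\cS^B$ with the translate of the Haar measure of $\ker b$, and let $\mu^G_c$ be the image of this measure under $\rho f_c$.

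\begin{thm}\label{Classical}
For each of these four actions, the ergodic measures are exactly the $\mu_c^G$, $c\in\mathcal{C}$, and each is determined among them by its support. Part 2 of Theorem \ref{Main} holds with $G$, $\rho f_c(\cS^B)$, $\mu_c^G$ and the orbital measures of $G_n$.
\end{thm}

In many cases the signature group can be replaced by independent random variables.

\begin{thm}\label{Series}
\begin{enumerate}
\item For $\emptyset\ne I\subset[d]$ and $a\in\N$, let $Z^{I,a}$ be an array indexed by $\N^I$, all entries being independent and Haar distributed on $\cO$. For every $p$, the ergodic measures for the separate action are exactly the laws of $\nu$-tuples of series
\begin{equation}\label{HaarSeries}
T_{i_1\dots i_d}=\sum_{I_1\sqcup\dots\sqcup I_r=[d]}\ \sum_{a_1,\dots,a_r}c^{I_1,\dots,I_r}_{a_1,\dots,a_r}\ Z^{I_1,a_1}_{\mathbf{i}_{I_1}}\cdots Z^{I_r,a_r}_{\mathbf{i}_{I_r}},
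\end{equation}
with coefficients in $F$ tending to zero. Here $\mathbf{i}_I=(i_s)_{s\in I}$.
\item If $p>d$, the same holds for the action in Theorem \ref{Main} and for the mixed, symplectic and orthogonal actions, with the following changes. The $I_j$ are ordered lists that partition the slots. The arrays $Z^{I,a}=Z^{|I|,a}$ depend only on $|I|$ and $a$. In the last three cases $B$ is allowed as a factor, and $\rho$ is applied to the sum.
\end{enumerate}
\end{thm}

We call these expressions \emph{Haar series}. The smallest mixed case gives the $p$-adic analogue of the classification of conjugation-invariant measures in \cite{Pickrell,OV}.

\begin{cor}\label{Conjugation}
For every $p$, the ergodic measures for the action $A\mapsto gAg^{-1}$ of $\GL(\infty,\cO)$ on infinite matrices are the laws of $\lambda\,\mathrm{Id}+\mathbf{A}_{\mathbf{k}}$. They are parametrized bijectively by $\mathbf{k}\in\Delta$ and $\lambda\in F/\varpi^{-k_\infty}\cO$.
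\end{cor}

\begin{rmk}
For any invariant probability measure $\mathcal{M}$, the orbital measures converge almost surely, so almost every tensor is bounded. By Theorem \ref{Main}, the ergodic decomposition of $\mathcal{M}$ is then the law of the orbit closure of an $\mathcal{M}$-distributed tensor. For matrices, the orbit closure carries the same information as the asymptotic singular numbers used in \cite{Assiotis}.
\end{rmk}

\begin{rmk}
The condition on $p$ in Theorem \ref{Series} cannot be dropped. Let $p=2$, and consider the measure $\mu_c$ on pairs $(x,y)$ of orders $2$ and $4$ given by the coordinates
\[
x=\sum_t\xi^1(t)\otimes\xi^2(t),\qquad y=\sum_{t<t'}\xi^1(t)\otimes\xi^2(t)\otimes\xi^1(t')\otimes\xi^2(t').
\]
On its support, $x$ ranges over all matrices over $\cO$, the tensor $y$ is integral, and
\[
x_{12}x_{34}-x_{14}x_{32}=y_{1234}+y_{3412}-y_{1432}-y_{3214}.
\]
Suppose $\mu_c$ were the law of a Haar series, and let $\alpha Z+\beta Z^t$ be the terms of $x$ involving a given matrix $Z=Z^{2,a}$. Set $Z_{12}=Z_{34}=1$ and all other variables to zero. The left side is then $\alpha^2$. The right side is divisible by $2$, by symmetry under the permutation $(13)(24)$ of the indices. So $\alpha\in\varpi\cO$, and likewise $\beta\in\varpi\cO$. Then $x$ always has finite rank modulo $\varpi$, a contradiction. A related obstruction, also given by an iterated sum, was found over $\mathbb{F}_2$ by Mili\'cevi\'c \cite{Milicevic}.
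\end{rmk}

\subsection{Further directions}

\paragraph{Effective bounds.} Our proof does not bound the number of letters needed to describe a given orbit closure modulo $\varpi^m$. It would be useful to control this number, for instance through partition ranks.

\paragraph{Hua measures on tensors.} Theorem \ref{Main} provides the ergodic measures needed for harmonic analysis on tensors. We do not know a natural family of non-ergodic measures of order three or more with a decomposition as explicit as the one in \cite{Assiotis}.

\section{Asymptotic approximation by finite tensors}\label{Approximation}

In this section we show that the orbital measures of a bounded tensor converge, and we identify what the limit depends on.

A \emph{functor} $Y$ is a family of sets $Y(n)$, $0\le n<\infty$, together with maps $Y(n)\to Y(n')$, $y\mapsto g\cdot y$, for $g\in\Mat(n'\times n,\cO)$, compatible with products and identity matrices. Examples are $\Ten(n,\cO)$ and $\cS(n)$. \emph{Restriction} to a set of indices and \emph{extension by zero} are given by the evident matrices with entries $0$ and $1$. We write $\pi_I$ for the diagonal projection onto the indices in $I$. A map of functors is \emph{natural} if it commutes with all matrices.

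A \emph{point} of $Y$ is a sequence $T=(T_n)$, $T_n\in Y(n)$, compatible with restriction. Its \emph{age} is the subfunctor
\[
\Age(T)(N)=\{v\cdot T_n:\ n\ge0,\ v\in\Mat(N\times n,\cO)\}.
\]
For $T\in\Ten(\infty,\cO)$, we let $X_T(N)$ be the closure of $\Age(T)(N)$.

A map $Q$ between abelian groups has \emph{degree at most $D$} if all its $(D+1)$-fold differences vanish, where $\Delta_hQ(x)=Q(x+h)-Q(x)$. We use three standard facts.
\begin{itemize}
\item[(P1)] A composition of maps of degrees at most $D$ and $D'$ has degree at most $DD'$.
\item[(P2)] Every map between finite abelian $p$-groups has finite degree.
\item[(P3)] A non-zero map of degree at most $D$ on a finite group is non-zero at a proportion at least $2^{-D}$ of the points.
\end{itemize}
For (P1) and (P2) see \cite{AM}. Fact (P3) follows by induction, since the support of $\Delta_hQ$ is at most twice as large as that of $Q$.

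For $t\in\Ten(n,F)$, the \emph{$N$-sample} of $t$ is $v\cdot t$, where $v$ is Haar distributed on $\Mat(N\times n,\cO)$.

\begin{lem}\label{LowerBound}
For all $N,m$ there is $\delta>0$ such that, for every $n$ and $t\in\Ten(n,\cO)$, each value taken by the $N$-sample of $t$ modulo $\varpi^m$ has probability at least $\delta$.
\end{lem}

\begin{proof}
Regard the indicator of the event as an $\mathbb{F}_p$-valued function of $v$ modulo $\varpi^m$. By (P1) and (P2), its degree is bounded independently of $n$ and $t$. Now apply (P3).
\end{proof}

\begin{prop}\label{Convergence}
Let $T\in\Ten(\infty,\cO/\varpi^m)$. The law of the $N$-sample of $T_n$ converges as $n\to\infty$, and the limit depends only on $\Age(T)$.
\end{prop}

\begin{proof}
Let $\Gamma$ be an increasing union of finite abelian groups $\Gamma_j$, and let $Q:\Gamma\to\mathbb{R}/\Z$ have degree at most $D$. We first show that the averages $A_j(Q)$ of $e^{2\pi iQ}$ over $\Gamma_j$ converge. This is a very special case of the polynomial ergodic theorem of Zorin-Kranich \cite{ZK}; we give a direct proof using an idea of Walsh \cite{Walsh}.

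We use induction on $D$, the case $D=0$ being trivial. Suppose that $A_j(Q)$ does not tend to zero. Choose a subsequence along which $A_j(Q)\to A\ne0$ and along which the law of $\Delta_hQ\in(\mathbb{R}/\Z)^\Gamma$, for $h$ uniform in $\Gamma_j$, converges to a measure $\sigma$. This measure is carried by the closed set of maps of degree at most $D-1$. Each $x\in\Gamma$ eventually lies in $\Gamma_j$, and then $x+h$ is uniform in $\Gamma_j$. Therefore
\[
A\,e^{-2\pi iQ(x)}=\int e^{2\pi iQ'(x)}\,\sigma(dQ'),\qquad x\in\Gamma.
\]
Averaging gives $A\,\overline{A_j(Q)}=\int A_j(Q')\,\sigma(dQ')$ for \emph{every} $j$. The right side converges by induction and dominated convergence.

Now let $t_j\in\Ten(n_j,\cO/\varpi^m)$ be any sequence with $t_j=g_j\cdot t_{j+1}$ for some matrices $g_j$. Let $\Gamma$ be the direct limit of the groups $\Mat(N\times n_j,\cO/\varpi^m)$ under $v\mapsto vg_j$, and let $\Gamma_j$ be their images. The maps $v\mapsto v\cdot t_j$ define a single map of degree at most $d$ on $\Gamma$. Composing it with characters shows that the laws of the $N$-samples of $t_j$ converge.

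Taking $t_j=T_j$ gives the first assertion. If $T$ and $T'$ have the same age, we can choose the $t_j$ to be alternately larger and larger corners of $T$ and of $T'$. So the two limits agree.
\end{proof}

Call a measure on $\Ten(\infty,F)$ \emph{dissociated} if, for every $N$, the restrictions to $[N]$ and to $N+[N]$ are independent.

\begin{lem}\label{ErgodicMethod}
\begin{enumerate}
\item The total variation distance between the $N$-corner of $\Orb_n(T)$ and the law of the $N$-sample of $T_n$ tends to zero as $n\to\infty$.
\item If $T$ is unbounded, no subsequence of $\Orb_n(T)$ is tight.
\item Every ergodic measure is the weak limit of $\Orb_n(T)$ for some bounded $T$.
\item Every invariant dissociated measure is ergodic. In particular, every $\mu_c$ is ergodic.
\end{enumerate}
\end{lem}

\begin{proof}
1. The first $N$ rows of a Haar element of $\GL(n,\cO)$ are distributed as a Haar matrix conditioned to have rank $N$ modulo $\varpi$. The probability of this condition tends to one.

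2. Some restriction of $T_n$ to $d$ indices has norm $\|T_n\|$. Rescaling and applying Lemma \ref{LowerBound} with $m=1$, we see that the $d$-sample of $T_n$ has norm $\|T_n\|$ with probability at least $\delta$. Since $\|T_n\|\to\infty$, the claim follows from part 1.

3. This is Vershik's argument \cite{Vershik}. Let $\mu$ be ergodic and let $U$ be a cylinder set given by a ball in some corner. Then $\Orb_n(T)(U)$ is the conditional probability of $U$ given the $\GL(n,\cO)$-invariant Borel sets. By reverse martingale convergence and ergodicity, it tends to $\mu(U)$ almost surely. There are countably many such $U$ and they determine weak convergence. So $\Orb_n(T)\Longrightarrow\mu$ for almost every $T$, and such a $T$ is bounded by part 2.

4. Approximate an invariant set $U$ by an event depending on the $N$-corner. Permuting the indices, $U$ is equally well approximated by an event depending on the restriction to $N+[N]$. Independence gives $\mu(U)=\mu(U)^2$. Finally, the two restrictions define a homomorphism $\cS\to\cS(N)\times\cS(N)$. It is onto, as one sees by multiplying extensions by zero. Hence $\mu_c$ is dissociated.
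\end{proof}

\section{Proof of the main result}\label{ProofSection}

By Proposition \ref{Convergence}, we may replace a tensor by any other with the same age. Our first aim is to find a very regular replacement.

\begin{defn}
Cut $\N$ into consecutive blocks of length $k$. A point $Z$ of a functor is \emph{$k$-spreadable} if, for every $L$, its restriction to any $L$ blocks, taken in increasing order, equals $Z_{kL}$. It is \emph{spreadable} if it is $k$-spreadable for some $k$.
\end{defn}

The induction requires a wider class of spaces than tensors. Fix $m$. A \emph{module} is a functor $E$ such that each $E(n)$ is a finite abelian $p$-group, $E(0)=0$, and matrices act by homomorphisms that depend only on their reduction modulo $\varpi^m$. It has \emph{degree at most $h$} if all the maps $g\mapsto g\cdot y$ do. This property passes to submodules and quotients. The module $\Ten(n,\cO/\varpi^m)$ has degree at most $d$.

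If $E$ has degree at most $h$ and $y\in E(n)$, then
\begin{equation}\label{Local}
y=\sum_{I\subset[n],\ |I|\le h}\ \sum_{I'\subset I}(-1)^{|I\setminus I'|}\,\pi_{I'}\cdot y.
\end{equation}
Indeed, the identity holds when the outer sum is over all $I$, and the inner sum is an $|I|$-fold difference of $g\mapsto g\cdot y$. Thus $y$ is determined by its restrictions to at most $h$ indices, and a submodule $R$ is determined by $R(h)$. In particular, a non-zero module of finite degree has a simple submodule.

The proof of the following lemma is of a different nature from the rest and is given in the Appendix.

\begin{lem}\label{Embedding}
Let $E$ be a module of finite degree, $R$ a simple submodule, and $X$ the age of a point $T$ of $E$. If $X+R\ne X$, there is $a\ge0$ with the following property. Suppose that $y,y'\in X(a+n)$ restrict to $T_a$ on the first $a$ indices, and that $y'-y$ is an element of $R(n)$ placed on the last $n$ indices. Then $y=y'$.
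\end{lem}

We come to the key step.

\begin{prop}\label{Spreadable}
Every point of a module of finite degree has the same age as some spreadable point.
\end{prop}

\begin{proof}
We prove this for $E=P\oplus Q$, where $P$ has degree at most $h$ and $Q$ has degree at most $h-1$. We use induction on $h$ and, for fixed $h$, on the cardinality of $P(h)$. A module of degree $0$ vanishes, and the case $P=0$ is covered by the induction on $h$. So let $R\subset P$ be a simple submodule, $T$ a point of $E$, and $X=\Age(T)$.

\emph{Case 1: $X+R=X$.} By induction, the image of $X$ in $E/R$ is the age of a $k$-spreadable point $\bar Z$. Since the sets $E(n)$ are finite, $\bar Z$ lifts to a point of $E$. Label each set of $h$ blocks by the restriction of this lift to those blocks, an element of the finite set $E(kh)$. By Ramsey's theorem, there is an infinite set of blocks all of whose $h$-element subsets have the same label. Let $Z$ be the restriction of the lift to this infinite set. By \eqref{Local}, $Z$ is $k$-spreadable. It still lifts $\bar Z$, because $\bar Z$ is spreadable. Hence $\Age(Z)+R=X$.

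Choose $0\ne r\in R(l)$, and let $W$ be the $l$-spreadable point for which $W_{lL}$ is the sum of $L$ copies of $r$, one on each block. Its age consists of all finite sums of elements $g\cdot r$. This is a non-zero submodule of $R$, so it equals $R$. Now take blocks of length $k+l$, put $Z$ on the first $k$ indices of the blocks and $W$ on the last $l$, and add. The resulting point is spreadable and has age $\Age(Z)+\Age(W)=X$.

\emph{Case 2: $X+R\ne X$.} Take $a$ from Lemma \ref{Embedding}. Let $E^a(n)$ be the kernel of the restriction $E(a+n)\to E(a)$, with $g$ acting as $1_a\oplus g$. Restriction to the last $n$ indices is a map $E^a\to E$, split by extension by zero. So $E^a=E\oplus E'$, where $E'$ is its kernel. For $y\in E'(n)$ we have
\[
(1_a\oplus g)\cdot y=(1_a\oplus g)\cdot y-(0\oplus g)\cdot y,
\]
which is a first difference. Hence $E'$ has degree at most $h-1$, and the induction hypothesis applies to $E^a/R=(P/R)\oplus(Q\oplus E')$.

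Let $y_n\in X(a+n)$ be obtained from $T$ by selecting the indices $1,\dots,a,1,\dots,n$. Then $T'_n=y_n-\pi_{[a]}\cdot y_n$ defines a point $T'$ of $E^a$ that maps to $T$. By Lemma \ref{Embedding}, the quotient map $E^a\to E^a/R$ is injective on $\Age(T')$, so it identifies $\Age(T')$ with its image as a functor. By induction, the image is the age of a spreadable point. Hence so is $\Age(T')$, and so is its image $X$ under $E^a\to E$.
\end{proof}

We now relate spreadable tensors to signatures. Let $\cS_k(n)$ be the signature group formed with the letters in $[k]$ only. It is a quotient of $\cS(n)$, by forgetting the other words, and also a subgroup, by setting their coordinates to zero. Let $u_{kL}\in\cS_k(kL)$ be the signature of the sequence of $kL\times k$ matrices that, placed side by side, form the identity matrix. These elements define a $k$-spreadable point $u$ of $\cS_k$, and
\begin{equation}\label{Universal}
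\sS(\xi)=\big[\xi(1)\ \cdots\ \xi(L)\big]\cdot u_{kL}.
\end{equation}
Thus the age of $u$ is dense in $\cS_k$.

\begin{lem}\label{Linear}
Let $1\le e\le d$. The $k$-spreadable tensors of order $e$, over $\cO$ or $\cO/\varpi^m$, are exactly the tensors $\sum_{|w|=e}c_wu_w$, and each $c_w$ is an entry of this tensor. Every continuous natural map $\cS_k\to\Ten_e(\cdot,\cO)$ has the form $x\mapsto\sum_{|w|=e}c_wx_w$, with unique $c_w\in\cO$.
\end{lem}

\begin{proof}
Write an index as $(t,a)$, where $t$ is its block and $a\in[k]$ its position in the block. A multi-index $((t_s,a_s))_{s\le e}$ determines a word: its letters are the $a_s$, and $\tau$ records the relative order of the $t_s$. The tensor $u_w$ is the indicator of the multi-indices that determine $w$. A tensor is $k$-spreadable exactly when its entries depend only on this word, which proves the first assertion. A natural map sends $u$ to a spreadable tensor. By \eqref{Universal}, a continuous natural map is determined by the image of $u$.
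\end{proof}

Call $f_c$ \emph{finite} if $c$ has entries in $\cO$, only finitely many of them non-zero. We also regard $f_c$ as a map on each $\cS(n)$. Proposition \ref{Spreadable} and Lemma \ref{Linear} give, for each $T\in\Ten(\infty,\cO)$ and each $m$, a finite $f$ such that
\begin{equation}\label{ModM}
f(\cS(n))\equiv X_T(n)\pmod{\varpi^m}\qquad\text{for all }n.
\end{equation}
Here a congruence of sets means that their reductions are equal. To let $m\to\infty$, we have to make these descriptions compatible. This is the purpose of the next two results.

\begin{lem}\label{Splitting}
Let $\se$ be an idempotent substitution of $\cS_k$. Put $C=\{x:\se x=x\}$ and $K=\{y:\se y=1\}$. There is a natural homeomorphism $\cS_k\to C\times K$ of the form $z\mapsto(\se z,\kappa(z))$.
\end{lem}

\begin{proof}
Fix $z\in\cS_k(n)$ and consider the two maps $x\mapsto\se(xz)$ and $x\mapsto\se(x^{-1}z)$ from $C(n)$ to itself. By \eqref{Triangular} and $\se x=x$, the $w$-coordinate of either map is $\pm x_w$ plus a polynomial over $\cO$ in the coordinates of $x$ of lower order. By induction on the order, both maps are isometries for the supremum norm. An isometry of a compact metric space into itself is onto, so both are bijections.

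Bijectivity of the second map says that each $z$ factors uniquely as $z=xy$ with $x\in C$ and $y\in K$. Put $\kappa(z)=y$. Bijectivity of the first says that $(x,y)\mapsto(\se(xy),y)$ is a bijection of $C\times K$. This map and $(x,y)\mapsto xy$ are continuous natural bijections of compact spaces, and the lemma follows.
\end{proof}

\begin{prop}\label{ChangeOfVariables}
Let $f,f'$ be finite, with $f(\cS(n))\equiv f'(\cS(n))\pmod{\varpi^m}$ for all $n$. Then $f'\circ\theta\equiv f\pmod{\varpi^m}$ for some $\theta\in\Aut(\cS)$.
\end{prop}

\begin{proof}
Let $f,f'$ involve only letters in $[k]$. Unless stated otherwise, congruences are modulo $\varpi^m$.

\emph{Step 1: there is a substitution $\alpha$ of $\cS_k$ with $f'\alpha\equiv f$.} By compactness, there is a point $y$ of $\cS_k$ with $f'(y)\equiv f(u)$. Since $f(u)$ is spreadable, this relation survives restriction of $y$ to any infinite set of blocks. By Ramsey's theorem, for each $j$ some such restriction is $k$-spreadable modulo $\varpi^j$. Passing to a limit point, we may assume that $y$ is $k$-spreadable. By Lemma \ref{Linear}, $y=\alpha u$ for a linear map $\alpha$ of the coordinates that preserves the order. By \eqref{Universal} and continuity, $\alpha$ maps $\cS_k$ into itself and $f'\alpha\equiv f$. In the same way there is a substitution $\beta$ with $f\beta\equiv f'$.

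\emph{Step 2: isomorphic retracts.} The substitutions of $\cS_k$ form a closed submonoid of a matrix algebra over $\cO$. So $(\beta\alpha)^{j!}$ converges to an idempotent $\se$, and $f\se\equiv f$. Let $\gamma$ be a limit point of $(\beta\alpha)^{j!-1}$. Replace $\alpha$ by $\alpha\se$ and $\beta$ by $\se\gamma\beta$. The relations $f'\alpha\equiv f$ and $f\beta\equiv f'$ still hold. Now $\beta\alpha=\se$, and $\se'=\alpha\beta$ is an idempotent with $f'\se'\equiv f'$. Moreover, $\alpha$ and $\beta$ restrict to mutually inverse bijections between the images $C$ of $\se$ and $C'$ of $\se'$.

\emph{Step 3: exchanging the retracts.} Let $\kappa,\kappa'$ be given by Lemma \ref{Splitting} for $\se,\se'$. Define a natural homeomorphism $\theta_0(z,z')=(y,y')$ of $\cS_k\times\cS_k$ by
\[
\se'y=\alpha\se z,\qquad\kappa'(y)=\kappa'(z'),\qquad\se y'=\beta\se'z',\qquad\kappa(y')=\kappa(z).
\]
Then $f'(y)\equiv f'(\se'y)=f'(\alpha\se z)\equiv f(z)$.

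\emph{Step 4: extension to $\cS$.} Let $\mathsf{q}:\cS\to\cS_k\times\cS_k$ be the homomorphism that reads off the words with all letters in $[k]$ and those with all letters in $k+[k]$. Multiplying the two corresponding embeddings of $\cS_k$ gives a continuous natural section $\mathsf{s}$ of $\mathsf{q}$. Put
\[
\theta(x)=\mathsf{s}(\theta_0\mathsf{q}x)\,\mathsf{s}(\mathsf{q}x)^{-1}\,x.
\]
Then $\mathsf{q}\theta=\theta_0\mathsf{q}$, so $f'\theta\equiv f$. The same formula with $\theta_0^{-1}$ gives the inverse of $\theta$. Both maps descend to continuous natural maps of $\cS_{k'}$ for every $k'\ge2k$. By Lemma \ref{Linear} they are substitutions.
\end{proof}

\begin{prop}\label{Parametrization}
For every $T\in\Ten(\infty,\cO)$ there is $c\in\mathcal{C}$, $\|c\|\le1$, with $f_c(\cS(n))=X_T(n)$ for all $n$. For any such $c$, the $N$-sample of $T_n$ converges in law to $f_c(x)$, where $x$ is Haar distributed on $\cS(N)$.
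\end{prop}

\begin{proof}
Suppose that a finite $f_m$ satisfies \eqref{ModM}. Take a finite $f'$ satisfying \eqref{ModM} modulo $\varpi^{m+1}$. Proposition \ref{ChangeOfVariables} gives $\theta$ such that $f_{m+1}=f'\circ\theta$ is congruent to $f_m$ modulo $\varpi^m$, and $f_{m+1}$ has the same image as $f'$. By Lemma \ref{Linear}, the coefficients of the $f_m$ converge in norm to some $c\in\mathcal{C}$. The compact sets $f_c(\cS(n))$ and $X_T(n)$ agree modulo every $\varpi^m$, so they are equal.

Now fix $m$ and a finite $f\equiv f_c\pmod{\varpi^m}$ with letters in $[k]$. Modulo $\varpi^m$, the tensors $T$ and $f(u)$ have the same age. By Proposition \ref{Convergence}, their samples have the same limit. By \eqref{Universal}, the $N$-sample of $f(u)_{kL}$ is
\[
f\big(\sS(\xi(1))\cdots\sS(\xi(L))\big),
\]
with independent Haar matrices $\xi(t)$. The product is a random walk on the reduction of $\cS_k(N)$ modulo $\varpi^m$, a finite group. The support of its step distribution generates this group and contains the identity. Hence the walk converges to the uniform distribution.
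\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
\emph{Part 2.} The unbounded case is in Lemma \ref{ErgodicMethod}. In the bounded case we may rescale so that $\|T\|\le1$. Take $c$ from Proposition \ref{Parametrization}. That proposition and Lemma \ref{ErgodicMethod} give $\Orb_n(T)\Longrightarrow\mu_c$. So the orbit closure contains $\operatorname{supp}\mu_c=f_c(\cS)$. Conversely, $T_n\in f_c(\cS(n))$ for all $n$, so $T\in f_c(\cS)$ by compactness, and $f_c(\cS)$ is closed and invariant.

\emph{Part 1.} Combine part 2 with parts 3 and 4 of Lemma \ref{ErgodicMethod}.

\emph{Part 3.} Rescale so that $\|c\|,\|c'\|\le1$. Equal measures have equal supports. Conversely, suppose that the supports are equal. By Lemma \ref{ErgodicMethod}, $\mu_c$ and $\mu_{c'}$ are the limits of the orbital measures of some $T$ and $T'$. By part 2, these have the same orbit closure, so $X_T=X_{T'}$. Proposition \ref{Convergence} then gives $\mu_c=\mu_{c'}$.

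If $f_c(\cS)=f_{c'}(\cS)$, apply Proposition \ref{ChangeOfVariables} to finite truncations of $c$ and $c'$. For each $m$ this gives $\theta$ with $c\theta\equiv c'\pmod{\varpi^m}$. Conversely, such congruences imply that the two compact images agree modulo every $\varpi^m$, and so are equal.

\emph{Part 4.} By part 1 and Lemma \ref{ErgodicMethod}, the ergodic measures are exactly the invariant dissociated ones, and these form a closed set. By Lemma \ref{LowerBound} and passage to the limit, if $\|c\|\le1$, then each residue class modulo $\varpi^m$ that meets the $N$-corner of $\operatorname{supp}\mu_c$ has mass at least $\delta=\delta(N,m)$. The largest norm in the $d$-corner of $\operatorname{supp}\mu_c$ is $\|c\|$. After rescaling, we see that it is attained with probability at least $\delta(d,1)$.

Hence either mode of convergence forces $\|c_j\|$ to be bounded, and we may assume that all norms are at most one. If $\mu_{c_j}\Longrightarrow\mu_c$, the lower bound shows that, for given $N$ and $m$, the measures eventually charge the same classes. So the supports converge. Conversely, if the supports converge, every limit point of the precompact sequence $\mu_{c_j}$ is ergodic and has the support of $\mu_c$. By part 3 it equals $\mu_c$.
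\end{proof}

\section{Other classical groups and explicit series}\label{OtherGroups}

We treat the form $B$ as one more tensor, apply Section \ref{ProofSection} to the pair $(T,B)$, and then condition on the value of the form.

In the mixed, symplectic and orthogonal cases, put
\[
\cB(N)=\{D+\varepsilon D^t:D\in\Mat(N\times N,\cO)\}.
\]
This is a direct summand of the $\cO$-module of all matrices. We will use the following fact, valid for $m\ge0$:
\begin{equation}\label{SmallElements}
b\big(\{y\in\cS(N):y\equiv1\bmod\varpi^m\}\big)=\varpi^m\cB(N).
\end{equation}
To see it, let $\xi$ be a single matrix with columns $\varpi^mz,z',0,\dots$, and let $\xi'$ have columns $0,z',0,\dots$. Then $y=\sS(\xi)\sS(\xi')^{-1}$ is congruent to $1$ and has $y_{w_0}=\varpi^mz\otimes z'$. Products of such elements give \eqref{SmallElements}.

\begin{lem}\label{Relative}
For $T\in\Ten(\infty,\cO)$ there is $c\in\mathcal{C}$, $\|c\|\le1$, such that $X_{(T,B)}(N)=(f_c,b)(\cS(N))$ for all $N$.
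\end{lem}

\begin{proof}
The separate case is Proposition \ref{Parametrization}. In the other cases, write $X=X_{(T,B)}$. Call a subset $Y$ of $\Ten(N,\cO)\times\cB(N)$ \emph{saturated} if, for all $(t,D)\in Y$, $m\ge0$ and $D'\in D+\varpi^m\cB(N)$, there is $t'\equiv t\pmod{\varpi^m}$ with $(t',D')\in Y$. By \eqref{SmallElements}, the set $(f,b)(\cS(N))$ is saturated for every finite $f$.

The set $X(N)$ is saturated too. Indeed, by Lemma \ref{LowerBound}, the $N$-sample $v\cdot(T,B)_{2n}$ is congruent to $(t,D)$ modulo $\varpi^m$ with probability at least $\delta$ for all large $n$. Let $v_1$ and $v_2$ consist of the odd and even columns of $v$, so that $v\cdot B=v_1v_2^t+\varepsilon v_2v_1^t$. With probability tending to one, $v_2^t$ has a left inverse over $\cO$. Choose $v$ with both properties. Then $D'-v\cdot B\in\varpi^m\cB(N)$, and changing $v_1$ by a multiple of $\varpi^m$ makes $v\cdot B=D'$.

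We now construct finite $f_m$ with $(f_m,b)(\cS)\equiv X\pmod{\varpi^m}$, starting from $f_0=0$. Given $f_m$, use \eqref{ModM} to find a finite $(f',b')$ whose image is $X$ modulo $\varpi^{m+1}$. By saturation, $(\varpi f',b')$ and $(\varpi f_m,b)$ have the same image modulo $\varpi^{m+1}$. Proposition \ref{ChangeOfVariables} gives $\theta$ with $f'\theta\equiv f_m\pmod{\varpi^m}$ and $b'\theta\equiv b\pmod{\varpi^{m+1}}$. Put $f_{m+1}=f'\theta$, and pass to the limit as in Proposition \ref{Parametrization}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Classical}]
Let $T=\rho T$ have entries in $\cO$, let $m\ge1$, and let $v$ be a Haar $\ell N\times\ell n$ matrix. We claim that, modulo $\varpi^m$, the $\ell N$-corner of the orbital measure of $G_n$ is
\begin{equation}\label{Conditioned}
\mathsf{Law}\big(\rho(v\cdot T_{\ell n})\ \big|\ v\cdot B_{\ell n}\equiv B_{\ell N}\bmod\varpi^m\big),
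\end{equation}
up to an error that tends to zero with $n$, uniformly in $T$.

In the separate and mixed cases, $\rho(v\cdot T_{\ell n})$ involves only the colour-preserving blocks $v_{11},\dots,v_{\ell\ell}$ of $v$. The separate case then follows as in Lemma \ref{ErgodicMethod}. In the other cases, the conditional law of $v$ is invariant under right multiplication by $G_n$, so it suffices to check transitivity. In the mixed case, the condition implies $v_{11}v_{22}^t\equiv1$. The group $\GL(n,\cO)$ is transitive on such pairs modulo $\varpi^m$, because the kernel of $v_{11}$ and the image of $v_{22}^t$ are complementary free submodules of $(\cO/\varpi^m)^n$. In the symplectic and orthogonal cases, $G_n$ is transitive on the solutions of $vB_{2n}v^t=B_{2N}$ over $\cO/\varpi^m$. This follows from Witt's extension theorem over that local ring (see \cite{Knus}) and Hensel's lemma. The claim is proved.

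Take $c$ from Lemma \ref{Relative}. By Proposition \ref{Parametrization}, applied to $(T,B)$, the measure \eqref{Conditioned} converges to the law of $\rho f_c(x)$, where $x$ is Haar distributed on $\cS(\ell N)$ and conditioned on $b(x)\equiv B_{\ell N}$. This event has positive probability. By \eqref{SmallElements} and extension by zero, the groups $\{x\in\cS(\ell N):b(x)\equiv0\}$ and $\ker b\subset\cS$ have the same image in $\cS(\ell N)$ modulo $\varpi^m$. So the limit is the $\ell N$-corner of $\mu_c^G$ modulo $\varpi^m$. Hence the orbital measures converge to $\mu_c^G$.

The support $\rho f_c(\cS^B)$ of this measure is compact and $G$-invariant. It contains $T$, since $(T,B)\in(f_c,b)(\cS)$. So it is the orbit closure of $T$. If $T$ and $T'$ have the same $G$-orbit closure, then $X_{(T,B)}=X_{(T',B)}$, and the same $c$ serves for both.

If $T$ is unbounded, a permutation matrix in $G_n$ moves a largest entry of $T_{\ell n}$ into the $\ell d$-corner. Apply Lemma \ref{LowerBound} to the pair formed by $B_{\ell n}$ and by $T_{\ell n}$ rescaled to norm one, and use \eqref{Conditioned} with $m=1$. The $\ell d$-corner then has norm $\|T_{\ell n}\|$ with probability bounded away from zero, so no subsequence is tight.

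Finally, the proofs of parts 3 and 4 of Lemma \ref{ErgodicMethod} apply with $G_n$ in place of $\GL(n,\cO)$, with $\ker b$ in place of $\cS$, and with corners of size divisible by $\ell$. So every $\mu_c^G$ is ergodic, and every ergodic measure is the limit of the orbital measures of a bounded tensor. Its support is the orbit closure of that tensor, which determines the limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Series}]
The law of a Haar series is invariant and dissociated, hence ergodic, and its support is the image of the series. An ergodic measure is determined by its support. So it suffices to show that the coordinates of $\cS^B$ entering $\rho f_c$ can be parametrized surjectively by Haar series with coefficients in $\cO$. For the action in Theorem \ref{Main}, we take $b=0$, $B=0$ and $\rho$ equal to the identity.

\emph{Part 1.} Call a pair (index, letter) a \emph{variable}, and give it the colour of its index. Let $(A_1,\dots,A_r)$ be an ordered partition of a set $A$ of variables with distinct colours. Let $x(A_1,\dots,A_r)$ be the coordinate on $\cS$ that is given on signatures by
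\[
\sum_{t_1<\dots<t_r}\ \prod_{j=1}^r\ \prod_{(i,a)\in A_j}\xi(t_j)_{i,a}.
\]
Only such coordinates enter $\rho f_c$, and we ignore all others. Call the partition \emph{leading} if the variable of least colour lies in $A_1$.

If this variable lies in $A_j$ with $j>1$, multiply out the two sums in $x(A_1,\dots,A_{j-1})\,x(A_j,\dots,A_r)$. The result is $x(A_1,\dots,A_r)$ plus coordinates in which that variable lies in an earlier part. By induction on $|A|$ and $j$, every coordinate is an integer combination of products of leading coordinates. Each product runs over a partition of $A$, and the formula depends only on the pattern of colours. The leading coordinates with given letters and a given pattern on a set $I$ of colours form an array indexed by $\N^I$. It remains to show that the leading coordinates can be prescribed arbitrarily in $\cO$.

For a variable $\zeta$, setting to zero all entries that involve $\zeta$ is an endomorphism $\mathsf{z}_\zeta$ of $\cS$. These endomorphisms are idempotent and commute. Given $A$ and $\lambda\in\cO$, start from the signature $\gamma$ of a single matrix supported on $A$ whose entries there have product $\lambda$. For each $\zeta\in A$ in turn, replace $\gamma$ by $\gamma\,\mathsf{z}_\zeta(\gamma)^{-1}$. We obtain an element $1+\beta_A\in\cS$, where $\beta_A$ is supported on partitions of $A$ and $\beta_A(A)=\lambda$.

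For a leading partition $(A_1,\dots,A_r)$ of $A$, take the iterated group commutator of $1+\beta_{A_1},\dots,1+\beta_{A_r}$, formed with the values $\lambda,1,\dots,1$. It equals
\[
1+[\dots[\beta_{A_1},\beta_{A_2}],\dots,\beta_{A_r}].
\]
The bracket is supported on partitions of $A$ with at least $r$ parts. Its only term beginning with $\beta_{A_1}$ is $\beta_{A_1}\cdots\beta_{A_r}$. So multiplying $x$ by this commutator adds $\lambda$ to $x(A_1,\dots,A_r)$. Any other leading coordinate that changes has a larger underlying set, or the same set and more parts. Working in increasing lexicographic order of $(|A|,r)$, we can prescribe finitely many leading coordinates. By compactness we can prescribe all of them.

\emph{Part 2.} Since $p>d$, the maps $\exp$ and $\log$ are mutually inverse natural bijections between $\mathfrak{m}$ and $1+\mathfrak{m}$. By Lazard's inversion of the Baker--Campbell--Hausdorff formula \cite{Lazard}, $\exp(\log x+\log y)$ is a product of powers of $x$, $y$ and their iterated commutators, with $p$-integral exponents. Hence $\log\cS$ is a closed additive subgroup of $\mathfrak{m}$, stable under matrices. So is $\mathfrak{l}=\log\cS\cap\ker b$. Since $x_{w_0}$ vanishes on $\mathfrak{m}^2$, we have $b\circ\log=b$.

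A scalar matrix $\lambda$ with $\lambda^{p-1}=1$ multiplies the coordinates of order $e$ by $\lambda^e$. These characters are distinct for $1\le e\le d$. So $\log\cS$ and $\mathfrak{l}=\bigoplus_e\mathfrak{l}_e$ are graded by order.

Call a homogeneous element $y\in\log\cS(e)$ of order $e$ \emph{multilinear} if its entries vanish unless the multi-index is a permutation of $[e]$. The operator $\mathsf{M}=\sum_{I\subset[e]}(-1)^{e-|I|}\pi_I$, a signed sum of the actions of the $\pi_I$, projects onto such elements. For $\mathbf{i}\in[n]^e$, let $\iota_{\mathbf{i}}$ be the $n\times e$ matrix whose $s$-th column is the $i_s$-th basis vector. For multilinear $y$ and $Z\in\Ten_e(n,\cO)$, put
\[
Z*y=\sum_{\mathbf{i}}Z_{\mathbf{i}}\,(\iota_{\mathbf{i}}\cdot y).
\]
The scalar $Z_{\mathbf{i}}$ can be absorbed into one column of $\iota_{\mathbf{i}}$. So $Z*y$ lies in $\log\cS(n)$, and in $\mathfrak{l}(n)$ if $y\in\mathfrak{l}(e)$. Each coordinate of $Z*y$ is a linear combination of the tensors obtained by permuting the slots of $Z$, so the definition extends to $n=\infty$.

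The multilinear elements of $\mathfrak{l}_e(e)$ form a metrizable abelian pro-$p$ group. Choose topological generators $y_{e,a}$ that tend to zero as $a\to\infty$. For $x\in\mathfrak{l}_e(n)$, comparing entries gives
\[
e!\,x=\sum_{\mathbf{i}}\iota_{\mathbf{i}}\cdot\mathsf{M}(\iota_{\mathbf{i}}^t\cdot x).
\]
Since $e!$ is invertible in $\Z_p$, the map $(Z^{e,a})\mapsto\sum_{e,a}Z^{e,a}*y_{e,a}$ is onto $\mathfrak{l}(n)$. By compactness this also holds for $n=\infty$.

If $B\ne0$, take a multilinear $y\in\log\cS(2)$ of order two with $(Z*y)_{w_0}=Z$. One is obtained by applying $\mathsf{M}$ to the order two part of $\log\sS(\xi)$, where $\xi$ is the single matrix $[1_2\ 0]$. Put $x_B=B*y$ if $\varepsilon=0$, and $x_B=(B/2)*y$ otherwise, so that $b(x_B)=B$. If $B=0$, put $x_B=0$. Then
\[
\exp\Big(x_B+\sum_{e,a}Z^{e,a}*y_{e,a}\Big)
\]
ranges over $\cS^B$, and its coordinates are Haar series with coefficients in $\cO$.
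\end{proof}

\begin{proof}[Proof of Corollary \ref{Conjugation}]
The law of $\lambda\,\mathrm{Id}+\mathbf{A}_{\mathbf{k}}$ is invariant and dissociated, hence ergodic. By Theorem \ref{Classical}, completeness of the list follows once every compact orbit closure is shown to be the support of one of these laws.

Let $A$ be a bounded matrix. By the transitivity used for the mixed case of \eqref{Conditioned}, a matrix $A'$ lies in the closure of the conjugacy class of $A$ if and only if $(A',\mathrm{Id})$ lies in the orbit closure of $(A,\mathrm{Id})$ for the separate action. By Theorem \ref{Series}, the latter is the set of pairs
\[
\Big(\sum c_{aa'}X^a\otimes Y^{a'}+\sum c_aZ^a,\ \ \sum c'_{aa'}X^a\otimes Y^{a'}+\sum c'_aZ^a\Big),
\]
where the vectors $X^a,Y^a$ and the matrices $Z^a$ range over all integral values. The coefficients of the second series lie in $\cO$. Since $\mathrm{Id}$ has infinite rank modulo $\varpi$, some $c'_a$ is a unit, say $c_1'$. Setting the second series equal to $\mathrm{Id}$ determines $Z^1$ and leaves the other variables free. The first series becomes $(c_1/c_1')\,\mathrm{Id}$ plus a Haar series for the separate action. By Theorem \ref{BQTheorem}, that series has the law of some $\mathbf{A}_{\mathbf{k}}$.

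For uniqueness, the submatrix of $\lambda\,\mathrm{Id}+\mathbf{A}_{\mathbf{k}}$ with odd rows and even columns is distributed as $\mathbf{A}_{\mathbf{k}}$, so the law determines $\mathbf{k}$. A change of $\lambda$ by an element of $\varpi^{-k_\infty}\cO$ is absorbed by the $Z_{ii}$. Conversely, if $\lambda$ and $\lambda'$ give the same law, then $(\lambda-\lambda')\,\mathrm{Id}$ lies in the support of $\mathbf{A}_{\mathbf{k}}$. If $\lambda-\lambda'\notin\varpi^{-k_\infty}\cO$, this would make $\mathrm{Id}$ congruent modulo $\varpi$ to a matrix of finite rank, which is impossible.
\end{proof}

\section{Appendix: Proof of Lemma \ref{Embedding}}

Put $\tilde X=X+R$, a subfunctor of $E$ that strictly contains $X$. As in \cite{BDR}, where the idea is attributed to Snowden, we look for a multilinear equation for $X$ inside $\tilde X$. Call $\varphi:\tilde X(D)\to\mathbb{F}_p$ \emph{multi-additive} if, for every $n$ and $y\in\tilde X(n)$, the function $v\mapsto\varphi(v\cdot y)$ is additive in each row of $v\in\Mat(D\times n,\cO)$.

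\emph{Step 1: some non-zero multi-additive $\varphi$ vanishes on $X(D)$.} Choose $n_0$ with $\tilde X(n_0)\ne X(n_0)$, and let $\psi:E(n_0)\to\mathbb{F}_p$ be the indicator of the complement of $X(n_0)$. By (P1) and (P2), the functions $g\mapsto\psi(g\cdot y)$, for all $n$ and $y\in\tilde X(n)$, have bounded degree. They are not all constant, since $\psi(0)=0$. Let $D\ge1$ be the largest of their degrees.

The $D$-fold differences of these functions do not depend on the base point and are additive in each increment. So one of them is non-zero for increments $g_1,\dots,g_D$ that each have a single non-zero row. Let $H$ be the $n_0\times D$ matrix whose $j$-th column is the basis vector marking the non-zero row of $g_j$, and define
\[
\varphi(z)=\sum_{I\subset[D]}(-1)^{D-|I|}\,\psi(H\pi_I\cdot z),\qquad z\in\tilde X(D).
\]
Then $\varphi(v\cdot y)$ is the $D$-fold difference of $g\mapsto\psi(g\cdot y)$ with increments $H\pi_{\{j\}}v$, $j\in[D]$. So $\varphi$ is multi-additive and non-zero. It vanishes on $X(D)$ because $X$ is a subfunctor.

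From now on, let $\varphi$ be a function with these three properties for which $D$ is minimal. We have $D\ge1$, since $\tilde X(0)=X(0)$.

\emph{Step 2: $\varphi$ is affine along part of $R$.} Let $z\in\tilde X(D)$, $I\subset[D]$ and $r\in\pi_I\cdot R(D)$. Place $z$ and $r$ on disjoint sets of indices and add them, obtaining an element of $\tilde X(D+|I|)$. We recover $z+r$ from it by a matrix whose rows in $I$ are sums of two basis vectors. Expanding in these rows gives
\begin{equation}\label{Expansion}
\varphi(z+r)=\sum_{I'\subset I}\varphi\big(\pi_{[D]\setminus I'}\cdot z+\pi_{I'}\cdot r\big).
\end{equation}
The term with $I'=\emptyset$ is $\varphi(z)$. Since $\varphi$ vanishes on $X$ but not on $X+R$, the case $I=[D]$ shows that some term with $I'\ne\emptyset$ is not identically zero on $\tilde X(D)\times R(D)$. Let $I$ be a minimal non-empty set with this property, and let $I^c=[D]\setminus I$. Then \eqref{Expansion} becomes
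\begin{equation}\label{Affine}
\varphi(z+r)=\varphi(z)+\varphi(\pi_{I^c}\cdot z+r),\qquad z\in\tilde X(D),\quad r\in\pi_I\cdot R(D).
\end{equation}

For a suitable $r$, the last term is a non-zero multi-additive function of the restriction of $z$ to $I^c$. By minimality of $D$, it does not vanish on $X$. So there is $z_0\in\pi_{I^c}\cdot X(D)$ for which
\[
\chi(r)=\varphi(z_0+r),\qquad r\in\pi_I\cdot R(D)\cong R(|I|),
\]
is not identically zero. Taking $z=z_0+r'$ in \eqref{Affine} shows that $\chi$ is additive.

\emph{Step 3: conclusion.} Since $z_0$ belongs to the age of $T$, its restriction to $I^c$ equals $v_0\cdot T_a$ for some $a$ and some matrix $v_0$. We show that this $a$ works.

Let $y,y'$ be as in the lemma, with difference $r\in R(n)$. For $v\in\Mat(|I|\times n,\cO)$, apply to $y$ and $y'$ the matrix that acts by $v_0$ from the first $a$ indices to $I^c$, and by $v$ from the last $n$ indices to $I$. We obtain elements $z$ and $z+v\cdot r$ of $X(D)$, with $\pi_{I^c}\cdot z=z_0$. Since $\varphi$ vanishes at both, \eqref{Affine} gives $\chi(v\cdot r)=0$.

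The elements $r$ of $R$ with $\chi(v\cdot r)=0$ for all $v$ form a submodule, because $\chi$ is additive. It is proper, because $\chi\ne0$. As $R$ is simple, it is zero. Hence $r=0$ and $y=y'$. \qed

\end{document}
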